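\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]
\newtheorem{condition}{\bf Condition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

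\begin{document}

\title{\bf Null Controllability for Higher Order Parabolic Equations with Coefficients Jumping across an Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Second order parabolic equations are known to be null controllable from any open set even when their coefficients jump across an interface. For operators of plate type, the known Carleman estimates at an interface do not apply, because these operators have multiple characteristics. We prove a global Carleman estimate for operators of any order $2m\geq 4$ with such jumps. The jumps are arbitrary, the interface may be of class $C^{1,\gamma}$ or have corners, and the boundary conditions are of general variational type. As consequences, we obtain null controllability from any open set in the presence of bounded potentials, the Lebeau--Robbiano spectral inequality with the optimal exponent, and logarithmic decay for composite Kirchhoff--Love plates damped on any open set.
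\end{abstract}

\section{Introduction}

Let $T>0$, $\gamma\in(0,1)$, and let $n,m\geq 2$ be integers. Let $G\subset\R^n$ be a bounded Lipschitz domain with boundary $\Gamma$, and let $\Sigma\subset G$ be a compact Lipschitz hypersurface without boundary, called the interface. Denote by $G_1,\dots,G_q$ the connected components of $G\setminus\Sigma$. Fix a nonempty open set $G_0\subset G$. A function on $G$ is called piecewise smooth if it agrees on each $G_j$, $1\le j\le q$, with an element of $C^\infty(\R^n)$. We write $\|\cdot\|_E$ for the norm of $L^2(E)$.

Let $a_0$ and $a_{\alpha\alpha'}=a_{\alpha'\alpha}$ ($|\alpha|,|\alpha'|\leq m$) be real and piecewise smooth, with $\inf_G a_0>0$. Put $H=L^2(G,a_0\,dx)$ and
\[
\fa(u,v)=\sum_{|\alpha|,|\alpha'|\leq m}\int_G a_{\alpha\alpha'}\,\partial^\alpha u\,\overline{\partial^{\alpha'}v}\,dx .
\]
Let $V$ be a closed subspace of $H^m(G)$ which contains $H_0^m(G)$ and is stable under multiplication by functions in $C^\infty(\R^n)$. We assume that $\fa(u,u)\geq c\|u\|^2_{H^m(G)}$ on $V$ for some $c>0$. Denote by $A$ the self-adjoint operator in $H$ associated with $(\fa,V)$. Its domain $D(A)$ encodes the boundary conditions on $\Gamma$ and the natural transmission conditions on $\Sigma$.

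The following two conditions are assumed throughout.

\begin{condition}\label{c.geo}
Near each of its points, and in suitable Cartesian coordinates, $\Gamma\cup\Sigma$ is given by $x_n+F(x')=0$, where $F$ is the sum of a convex function and a $C^{1,\gamma}$ function. At points of $\Gamma$, the domain $G$ is the side $x_n+F(x')>0$. Each connected component of $\Sigma$ is of class $C^{1,\gamma}$ near at least one of its points.
\end{condition}

\begin{condition}\label{c.op}
For $1\le j\le q$ there is a smooth Riemannian metric $g_j$ on $\R^n$ such that
\[
a_0^{-1}\sum_{|\alpha|,|\alpha'|\le m}(-1)^{|\alpha'|}\partial^{\alpha'}\big(a_{\alpha\alpha'}\partial^\alpha\,\cdot\,\big)=(-\Delta_{g_j})^m+R_j\quad\text{in }G_j,
\]
where the differential operator $R_j$ has order at most $3m/2$.
\end{condition}

\begin{remark}
Condition \ref{c.geo} holds when $\Gamma$ and $\Sigma$ are of class $C^{1,\gamma}$. A component of $\Sigma$ may also be the boundary of a convex polyhedron or, for $n=2$, any simple polygon. No relation between the metrics $g_j$ is required. For $m=2$, Condition \ref{c.op} only says that the principal symbol is the square of a positive quadratic form. The model case is the composite Kirchhoff--Love plate, for which $n=m=2$ and
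\[
\fa(u,v)=\int_G B\,\big[(1-\nu)\nabla^2u:\nabla^2\bar v+\nu\,\Delta u\,\Delta\bar v\big]dx .
\]
The density $a_0$, the rigidity $B$ and the Poisson ratio $\nu$ may all jump, subject to $\inf B>0$ and $\sup|\nu|<1$. The choices $V=H^2_0(G)$ and $V=H^2(G)\cap H^1_0(G)$ give the clamped and the simply supported plate. The free plate is obtained with $V=H^2(G)$ after adding a constant to $A$. For general $m$, an example is $\fa(u,v)=\int_G B\,\nabla^mu:\nabla^m\bar v\,dx$ on $H^m_0(G)$, with $B$ and $a_0$ positive and piecewise constant.
\end{remark}

We study the control system
\begin{equation}\label{e.con}
\left\{\begin{alignedat}{2}
&y_t+Ay=by+\chi_{G_0}f&&\quad\text{in }(0,T),\\
&y(0)=y_0 .
\end{alignedat}\right.
\end{equation}
Here $y_0\in H$, the potential $b\in L^\infty((0,T)\times G)$ is real, and $f\in L^2((0,T)\times G_0)$ is the control. The system has a unique solution $y\in C([0,T];H)\cap L^2(0,T;V)$.

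\begin{definition}
We say that \eqref{e.con} is null controllable at time $T$ if every $y_0\in H$ admits a control $f$ for which $y(T)=0$.
\end{definition}

Our first result is as follows.

\begin{theorem}\label{t.con}
The system \eqref{e.con} is null controllable at every time $T>0$. The control can be chosen so that $\|f\|_{(0,T)\times G_0}\leq \mathcal C\|y_0\|_H$, where
\begin{equation}\label{e.cost}
\mathcal C=\exp\Big[C\Big(1+T^{-\frac{2}{3m-2}}+\|b\|_\infty^{\frac{2}{3m}}+T\|b\|_\infty\Big)\Big]
\end{equation}
and $C$ is independent of $T$, $b$ and $y_0$.
\end{theorem}

Next, let $(e_k)$ be an orthonormal basis of $H$ with $Ae_k=\Lambda_ke_k$. We have the following spectral inequality.

\begin{theorem}\label{t.spec}
There is $C>0$ such that, for all $\Lambda\geq1$ and $u\in\operatorname{span}\{e_k:\Lambda_k\leq\Lambda\}$,
\[
\|u\|_G\leq Ce^{C\Lambda^{1/(2m)}}\|u\|_{G_0}.
\]
\end{theorem}

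\begin{remark}
The exponent $1/(2m)$ is optimal if $G\setminus\overline{G_0}\neq\emptyset$. Indeed, for $\phi\in C^\infty(\R^n;\R)$ and $\tau\ge1$, coercivity and interpolation give Davies' bound $\|e^{\tau\phi}e^{-tA}e^{-\tau\phi}\|\leq e^{C\tau^{2m}t}$ (see \cite{Dav}). Let $u_0$ have unit norm and compact support in $G\setminus\overline{G_0}$. Take $t=\Lambda^{1/(2m)-1}$ and $\tau=\eps\Lambda^{1/(2m)}$ with $\eps$ small. Then the projection of $e^{-tA}u_0$ onto the modes $\Lambda_k\leq\Lambda$ tends to $u_0$ as $\Lambda\to\infty$, while its norm on $G_0$ is at most $Ce^{-c\Lambda^{1/(2m)}}$.
\end{remark}

Our third result concerns the damped plate equation and its higher order versions.

\begin{theorem}\label{t.dec}
Let $d\in L^\infty(G)$ be nonnegative, with $\inf_{G_0}d>0$. There is $C>0$ such that the solution of $y_{tt}+Ay+dy_t=0$ with initial data $(y_0,y_1)\in D(A)\times V$ satisfies
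\[
\|y(t)\|_{H^m(G)}+\|y_t(t)\|_G\leq\frac{C}{[\log(2+t)]^{m}}\big(\|Ay_0\|_G+\|y_1\|_{H^m(G)}\big),\qquad t\geq0 .
\]
\end{theorem}

\begin{remark}
The set $G_0$ may lie in a single $G_j$, and there is no condition on the signs of the jumps. We do not treat interfaces that meet each other or $\Gamma$, nor convex corners of $\Gamma$. We do not claim that the power of $T$ in \eqref{e.cost} is optimal. Some structure such as Condition \ref{c.op} is to be expected, since unique continuation fails for general elliptic operators of order four with smooth coefficients \cite{Pli}.
\end{remark}

By duality and a reversal of time, Theorem \ref{t.con} reduces to the next estimate.

\begin{theorem}\label{t.obs}
With $\mathcal C$ as in \eqref{e.cost}, every solution of $z_t+Az=bz$ in $(0,T)$ with $z(0)\in H$ satisfies $\|z(T)\|_H\leq\mathcal C\|z\|_{(0,T)\times G_0}$.
\end{theorem}

For second order operators with smooth coefficients, null controllability and the spectral inequality go back to \cite{FI,LR95,LZ}. Jumps across an interface were treated by Doubova, Osses and Puel \cite{DOP} under a monotonicity condition. That condition was removed by Le Rousseau and Robbiano \cite{LRR10,LRR11}; see also \cite{LRL,DFLVW} for anisotropic and Lipschitz coefficients. For operators of higher order without an interface, we refer to \cite{EMZ} for the analytic case and to \cite{GK} for the operator $\partial_t+\Delta^2$. The work closest to ours is \cite{LRR20}, where Le Rousseau and Robbiano prove the analogues of Theorems \ref{t.spec} and \ref{t.dec} for the clamped bi-Laplacian of a smooth metric. More general boundary conditions are treated in \cite{LRZ,ZR}.

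Much less is known when both difficulties are present. The Carleman estimates of Bellassoued and Le Rousseau \cite{BLR} cover transmission problems of any order, but they require a sub-ellipticity condition which fails for $\Delta^2$. Hassine \cite{Has} obtains logarithmic decay for a transmission plate whose interface and boundary conditions allow a reduction to second order equations. Ervedoza, Imba, Mercado and Osses \cite{EIMO} prove exact observability for plates with discontinuous rigidity, under a sign condition on the jumps and a multiplier condition on the observation region. To our knowledge, apart from cases that reduce to second order, Theorems \ref{t.con}, \ref{t.spec} and \ref{t.dec} were open in the presence of jumps, even for a clamped plate made of two homogeneous materials with a smooth interface.

All our results come from one global Carleman estimate, Theorem \ref{t.car}. Its proof uses no traces on $\Sigma$ and no regularity of solutions up to $\Sigma$. If $\tau$ is the large parameter, we use interior estimates on both sides of $\Sigma$, up to a distance of order $1/\tau$. As in \cite{Pro,LRR20}, these are obtained by composing second order estimates, and they lose $m/2$ derivatives. We add a logarithmic term to the weight, which removes this loss at distance $1/\tau$ from $\Sigma$. The remaining layer is handled by a blow-up argument. That argument produces an unknown constant, which we overcome by making the weight much steeper on the observed side. Such a jump in the slope is also used in \cite{LRR10,LRL}.

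Section \ref{s.pre} collects some preliminary results, and Section \ref{s.car} contains the Carleman estimate. Theorem \ref{t.obs} is proved in Section \ref{s.obs}, and Theorems \ref{t.spec} and \ref{t.dec} in Section \ref{s.app}.

\section{Some preliminary results}\label{s.pre}

From now on, $C$ and $c$ are positive constants which may change between occurrences. We add a variable $s\in\R$ and put
\[
\cQ=\R\times G,\qquad P=A+\zeta(-\partial_s^2)^m,\qquad \zeta\in\{i,-i\}.
\]
For a function $U$ on $\cQ$, all norms are taken over the part of the indicated set that lies in $\cQ$. If $E\subset\R^n$, then $\|U\|_E$ stands for $\|U\|_{\R\times E}$, and $\|U\|=\|U\|_\cQ$. Functions in $C_0^\infty(\R;D(A))$ belong to $H^m(\cQ)$ and to $H^{2m}_{\rm loc}(\R\times(G\setminus\Sigma))$.

We shall use the classical interior estimate for an elliptic operator $\mathcal L$ of order $2m$ with smooth coefficients:
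\begin{equation}\label{e.int}
\sum_{|\alpha|\leq2m}r^{|\alpha|}\|\partial^\alpha U\|_{B(X,r)}\leq C\big(\|U\|_{B(X,2r)}+r^{2m}\|\mathcal LU\|_{B(X,2r)}\big),\qquad 0<r\le 1 .
\end{equation}
It applies to $P$, with a uniform constant, whenever $B(X,2r)\subset\R\times G_j$. On balls meeting $\Sigma$ or $\Gamma$ we only need the following Caccioppoli inequality.

\begin{lemma}\label{l.cac}
For $U\in C_0^\infty(\R;D(A))$, $X\in\R^{1+n}$ and $0<r\leq1$,
\[
\sum_{|\alpha|\leq m}r^{|\alpha|}\|\partial^\alpha U\|_{B(X,5r/8)}\leq C\big(\|U\|_{B(X,r)}+r^{2m}\|PU\|_{B(X,r)}\big).
\]
\end{lemma}

\begin{proof}
For $U,\Phi\in C_0^\infty(\R;V)$, let $\fb(U,\Phi)=\int_\R[\fa(U,\Phi)+\zeta(\partial_s^mU,\partial_s^m\Phi)_H]\,ds$. Since $\zeta=\pm i$, the Fourier transform in $s$ and interpolation in $G$ show that $|\fb(\Phi,\Phi)|\geq c\|\Phi\|^2_{H^m(\cQ)}$. Write $B=B(X,r)$ and
\[
\Theta=\sup_{r/2<t<r}\ \sum_{|\alpha|\leq m}(r-t)^{|\alpha|}\|\partial^\alpha U\|_{B(X,t)}<\infty .
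\]
Fix $t$, and put $\delta=r-t$ and $[\Phi]_k=\sum_{|\alpha|\leq k}\delta^{|\alpha|}\|\partial^\alpha\Phi\|$. Choose cut-off functions $\chi,\tilde\chi$, with derivatives of order $k$ bounded by $C\delta^{-k}$, such that $\chi=1$ on $B(X,t)$, $\tilde\chi=1$ near $\supp\chi$, and $\supp\tilde\chi\subset B(X,t+\delta/2)$. Then $[\tilde\chi U]_m\leq C\Theta$. By interpolation, $[\tilde\chi U]_{m-1}\leq\eps\Theta+C_\eps\|U\|_B$ for every $\eps>0$. The top order terms cancel in the next difference, so Leibniz's rule gives
\[
\delta^{2m}\big|\fb(\chi U,\chi U)-\fb(U,\chi^2U)\big|\leq C[\tilde\chi U]_m[\tilde\chi U]_{m-1}.
\]
Moreover, $|\fb(U,\chi^2U)|\leq C\|PU\|_B\|U\|_B$. Estimating $[\chi U]_m^2$ in this way and taking the supremum in $t$, we obtain
\[
\Theta^2\leq C\Theta\big(\eps\Theta+C_\eps\|U\|_B\big)+C\|U\|_B^2+Cr^{2m}\|PU\|_B\|U\|_B .
\]
It remains to take $\eps$ small.
\end{proof}

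Our weights are built from Lieberman's regularized distance \cite{Lie}.

\begin{lemma}\label{l.rho}
Let $F$ be the sum of a convex function and a $C^{1,\gamma}$ function near $0\in\R^{n-1}$, with $F(0)=0$. There are a ball $O$ centred at $0\in\R^n$, a constant $K\geq1$ and a $K$-Lipschitz function $\rho$ on $O$ with the same sign as $x_n+F(x')$, such that $\partial_n\rho\geq2/3$ almost everywhere. On $\{\rho\neq0\}$, the function $\rho$ is smooth and
\begin{equation}\label{e.rho}
|\rho|\leq K,\quad K^{-1}\leq|\nabla\rho|\leq K,\quad \nabla^2\rho\geq-K|\rho|^{\gamma-1}I,\quad |\partial^\alpha\rho|\leq C_\alpha|\rho|^{1-|\alpha|}\ \text{ for all }\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be a mollifier and $\mathcal F(x,t)=x_n+\int F(x'-\eps tz)\eta(z)\,dz$, with $\eps$ so small that $|\mathcal F_t|\leq1/2$. For $x$ near $0$, the equation $\rho=\mathcal F(x,\rho)$ has a unique small solution. It is Lipschitz in $x$, and $|\rho-x_n-F(x')|\leq|\rho|/2$. For $t\neq0$, the function $\mathcal F$ is smooth, and its derivatives of order $k\geq1$ are $O(|t|^{1-k})$. The convex part of $F$ contributes a convex function of $(x,t)$, and the $C^{1,\gamma}$ part contributes a function with Hessian $O(|t|^{\gamma-1})$. Implicit differentiation gives
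\[
(1-\mathcal F_t)\nabla\rho=\nabla_x\mathcal F,\qquad (1-\mathcal F_t)\nabla^2\rho(\xi,\xi)=\nabla^2_{x,t}\mathcal F(\tilde\xi,\tilde\xi),\quad\tilde\xi=(\xi,\xi\cdot\nabla\rho).
\]
These formulas, and further differentiation of the first one, yield all the assertions.
\end{proof}

Finally, we need a weighted identity on a product $O_1\times O_2$ of Euclidean open sets, each with a smooth Riemannian metric. Denote by $\nabla_k$, $\nabla_k^2$ and $\Delta_k$ the gradient, the Hessian and the Laplace--Beltrami operator of $O_k$. In the next statement, integrals are taken with respect to the product Riemannian measure.

\begin{theorem}\label{t.id}
Let $\ell_k\in C^4(O_k;\R)$ for $k=1,2$, let $\ell=\ell_1+\ell_2$, and let $\mu=\mu'+i\mu''$ with $\mu',\mu''\in\R$ and $|\mu|=1$. Set
\begin{gather*}
S_k=-\Delta_k-|\nabla_k\ell_k|^2,\qquad J_k=2\nabla_k\ell_k\cdot\nabla_k+\Delta_k\ell_k,\\
\cS=S_1+\mu'S_2+i\mu''J_2,\qquad \cJ=J_1+\mu'J_2+i\mu''S_2 .
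\end{gather*}
Then, for $u\in C_0^\infty(O_1\times O_2)$ and $v=e^\ell u$,
\begin{equation}\label{e.id}
\begin{aligned}
\|e^\ell(\Delta_1+\mu\Delta_2)u\|^2={}&\|\cS v\|^2+\|\cJ v\|^2+4\sum_{k=1}^2\int\nabla_k^2\ell_k(\nabla_kv,\nabla_k\bar v)\\
&+\sum_{k=1}^2\int\big[4\nabla_k^2\ell_k(\nabla_k\ell_k,\nabla_k\ell_k)-\Delta_k^2\ell_k\big]|v|^2 .
\end{aligned}
\end{equation}
\end{theorem}

This is a variant of the usual commutator identity. Its proof is given in Appendix \ref{s.id}.

\section{Carleman estimate across the interface}\label{s.car}

The aim of this section is the following estimate.

\begin{theorem}\label{t.car}
There exist $c_*\in(0,1]$, $C,\tau_0>0$ and measurable functions $W_\tau$ on $G$, with $1\leq W_\tau\leq Ce^\tau$, for which the following holds. Let $\zeta=\pm i$ and $\tau\geq\tau_0$. Let $I\subset\R$ be an open interval, and let $\psi(s)$ be a real polynomial of degree at most two with $|\psi'|+|\psi''|\leq c_*\tau$ on $I$. Then, for all $U\in C_0^\infty(I;D(A))$,
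\begin{equation}\label{e.car}
\tau^{3m/2}\|W_\tau e^\psi U\|\leq C\|W_\tau e^\psi PU\|+Ce^{2\tau}\|e^\psi U\|_{G_0}.
\end{equation}
\end{theorem}

\subsection{An estimate away from the interface}

In this subsection, each of $O_1,O_2$ is either a Euclidean ball, with a metric that is smooth on the whole space, or an open interval with the standard metric. The set $O_1$ is bounded. Let $\rho$ be a $K$-Lipschitz function on $O_1$ which is smooth and satisfies \eqref{e.rho} on $\{\rho\ne0\}$. Put
\[
P_0=(-\Delta_1)^m+\zeta(-\Delta_2)^m,\qquad p(r)=\int_0^r\exp\big(N\gamma^{-1}\sgn(t)|t|^\gamma\big)\,dt,
\]
where $N$ is a large number. Let $R$ be an operator of order at most $3m/2$ with bounded coefficients.

\begin{proposition}\label{p.one}
For every sufficiently large $N$ there are $L_0\geq 1$ and $C>0$ with the following property. Let $\lambda>0$, and let $\psi_k\in C^4(O_k;\R)$ satisfy $|\partial^\alpha\psi_k|\leq\lambda/L_0$ for $1\leq|\alpha|\leq4$. Set $e^\ell=|\rho|^{-N}e^{\lambda p(\rho)+\psi_1+\psi_2}$. Then every $U\in H^{2m}$ with compact support in $\{\lambda|\rho|>L_0\}\times O_2$ satisfies
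\begin{equation}\label{e.one}
\big\|\big(\lambda^{3m/2}+\lambda^m|\rho|^{-m}\big)e^\ell U\big\|\leq C\|e^\ell(P_0+R)U\| .
\end{equation}
If $O_2$ is an interval, the constants do not depend on it.
\end{proposition}

\begin{proof}
By density, we may assume that $U$ is smooth. Until the last sentence of the proof, $c$ and $C$ are independent of $N$.

\medskip
\emph{Step 1.} We first record the properties of the weight. Let $h(r)=\lambda p(r)-N\log|r|$ and
\[
\beta=h'=\lambda p'-\frac Nr,\qquad\kappa=h''=N\theta^2,\qquad\theta=\big(\lambda p'|r|^{\gamma-1}+r^{-2}\big)^{1/2}.
\]
For $|r|\leq K$, the function $p'$ lies between two positive constants that depend on $N$. Hence, if $L_0$ is large in terms of $N$, then for $|r|\leq K$ and $\lambda|r|>L_0$,
\begin{equation}\label{e.h1}
\tfrac12\lambda p'\leq\beta\leq2\lambda p',\qquad\frac{\lambda}{L_0}\leq\frac\beta N,\qquad\max\big\{|r|^{-1},N|r|^{\gamma-1}\big\}\leq\theta\leq\frac\beta N .
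\end{equation}
Using \eqref{e.h1} and $p''=N|r|^{\gamma-1}p'$, we also find
\begin{equation}\label{e.h2}
\begin{gathered}
\beta\geq\frac NK\geq1,\qquad\beta+\beta|r|^{\gamma-1}\leq\frac{C\kappa}N,\qquad\kappa\leq\beta\theta,\\
|\kappa'|\leq C\kappa\theta,\qquad|\kappa''|\leq C\kappa\theta^2 .
\end{gathered}
\end{equation}
From now on, $\beta,\kappa,\theta$ are evaluated at $r=\rho$. Let $\ell_1=h(\rho)+\psi_1$ and $\ell_2=\psi_2$. By \eqref{e.rho}, \eqref{e.h1} and \eqref{e.h2},
\begin{equation}\label{e.h3}
\begin{gathered}
|\nabla_1\ell_1-\beta\nabla_1\rho|+|\nabla_2\ell_2|\leq\frac{C\beta}N,\qquad|\nabla_2^2\ell_2|\leq\frac{C\kappa}N,\\
\nabla_1^2\ell_1(\xi,\bar\xi)\geq\kappa|\nabla_1\rho\cdot\xi|^2-\frac{C\kappa}N|\xi|^2,\\
|\Delta_1^2\ell_1|+|\Delta_2^2\ell_2|\leq C(\beta\theta^3+\kappa\theta^2+\beta)\leq\frac{C\kappa\beta^2}N .
\end{gathered}
\end{equation}

\medskip
\emph{Step 2.} We next estimate the factors of $P_0$. We have $P_0=Q_1\cdots Q_m$, where $Q_k=-\Delta_1-\mu_k\Delta_2$ and the $\mu_k$ are the roots of $(-\mu)^m=-\zeta$. These roots have modulus one and are not real. Let $Q=-\Delta_1-\mu\Delta_2$ be one of the factors. Take a smooth $u$ with compact support in $\{\lambda|\rho|>L_0\}\times O_2$, put $v=e^\ell u$, and define
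\[
E_0=\int\kappa\big(|\nabla_1\rho\cdot\nabla_1v|^2+\beta^2|v|^2\big),\qquad E=\int\kappa\big(|\nabla_1v|^2+|\nabla_2v|^2+\beta^2|v|^2\big).
\]
For large $N$, Theorem \ref{t.id} and \eqref{e.h3} give
\begin{equation}\label{e.q1}
\|\cS v\|^2+\|\cJ v\|^2+cE_0\leq\|e^\ell Qu\|^2+CE/N .
\end{equation}
Since $\kappa$ does not depend on the second variable, $(S_2v,\kappa v)$ is real, and
\begin{gather*}
(S_2v,\kappa v)=\int\kappa|\nabla_2v|^2+O(E/N),\qquad\Im(J_2v,\kappa v)=O(E/N),\\
|\Im(J_1v,\kappa v)|\leq CE_0+CE/N,\qquad\Re(S_1v,\kappa v)\geq\int\kappa|\nabla_1v|^2-CE_0-CE/N .
\end{gather*}
In the last inequality we used $|\nabla_1\kappa|\leq C\kappa\beta/N$. Also $\|\kappa v\|^2\leq E_0$, because $\kappa\leq\beta^2$. As $\mu''\neq0$, the imaginary part of $(\cJ v,\kappa v)$ yields
\[
\int\kappa|\nabla_2v|^2\leq C\big(\|\cJ v\|^2+E_0+E/N\big).
\]
The real part of $(\cS v,\kappa v)$ then yields $E\leq C(\|\cS v\|^2+\|\cJ v\|^2+E_0+E/N)$. Together with \eqref{e.q1}, this shows that, for large $N$,
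\begin{equation}\label{e.q2}
E\leq C\|e^\ell Qu\|^2 .
\end{equation}

Let $\omega=\kappa^{1/2}\beta$ and $0\leq k<m$. By \eqref{e.rho}, \eqref{e.h1} and \eqref{e.h2}, we have $|\nabla_1\omega^k|\leq C\theta\omega^k$ and $|\Delta_1\omega^k|\leq C\theta^2\omega^k$. Therefore, with $\tilde v=e^\ell\omega^ku$,
\[
\big|e^\ell[Q,\omega^k]u\big|^2\leq C\theta^2\big(|\nabla_1\tilde v|^2+\beta^2|\tilde v|^2\big).
\]
Since $\theta^2=\kappa/N$, this commutator is absorbed when \eqref{e.q2} is applied to $\omega^ku$. Thus $\|\omega^{k+1}e^\ell u\|\leq C\|\omega^ke^\ell Qu\|$. Applying this to the $m$ factors in turn, we arrive at
\begin{equation}\label{e.q3}
\|\omega^me^\ell U\|\leq C\|e^\ell P_0U\| .
\end{equation}

\medskip
\emph{Step 3.} It remains to absorb $R$. We have $1/\beta\leq|\rho|/N$ and $|(1/\beta)'|\leq1/N$. Hence, between two points of $\supp U$ at distance at most $4/\beta$, both $\beta$ and $e^\ell$ change by bounded factors. Cover $\supp U$ by balls of radius $1/\beta$, centred in $\supp U$, whose doubles have bounded overlap. Apply \eqref{e.int} to $P_0$ on each ball, multiply by the weights, and sum the squares. This gives
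\[
\sum_{|\alpha|\leq2m}\|\beta^{3m/2-|\alpha|}e^\ell\partial^\alpha U\|\leq C\|\beta^{3m/2}e^\ell U\|+C\|\beta^{-m/2}e^\ell P_0U\| .
\]
By \eqref{e.h2}, $\omega^2\geq cN\beta^3$ and $\beta\geq N/K$. So \eqref{e.q3} bounds the right-hand side by $CN^{-m/2}\|e^\ell P_0U\|$. For large $N$ we obtain $\|e^\ell RU\|\leq\frac12\|e^\ell P_0U\|$, and $P_0$ can be replaced by $P_0+R$ in \eqref{e.q3}. Finally, once $N$ is fixed, $\omega^2\geq c(\lambda^3+\lambda^2\rho^{-2})$, and \eqref{e.one} follows.
\end{proof}

Notice that, where $|\rho|$ is comparable to $1/\lambda$, the gain in \eqref{e.one} is the full power $\lambda^{2m}$.

\subsection{A local estimate at the interface}

Let $x_0\in\overline G$, and choose Cartesian coordinates with origin $x_0$. Let $O$ and $\rho$ be as in Lemma \ref{l.rho}, with $O$ of radius at most one, and put $O_\pm=\{x\in O:\pm\rho>0\}$. We say that $x_0$ is \emph{accessible from $O_+$} if $O_+\subset G_j$ for some $j\geq 1$ and one of the following holds:
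\begin{enumerate}
\item[(i)] $O\subset G$ and $O_-\subset G_k$ for some $k\geq 1$, where $k=j$ is allowed;
\item[(ii)] $O\cap G=O_+$.
\end{enumerate}
We assume this in the present subsection. We write $B_t$ for the ball of radius $t$ centred at the origin, and fix $r>0$ with $\overline{B_{5r}}\subset O$.

The next lemma is the only place where the two sides of $\Sigma$ interact.

\begin{lemma}\label{l.lay}
For each $\eps>0$ there is $C_\eps>0$ such that, for all $\tau\geq C_\eps$, all $U\in C_0^\infty(\R;D(A))$ and all $X=(s,x)$ with $|x|\leq2r$ and $\tau|\rho(x)|\leq1$,
\[
\|U\|_{B(X,1/\tau)}\leq\eps\|U\|_{B(X,8/\tau)}+C_\eps\|U\|_{B(X,8/\tau)\cap\{\tau\rho>3/4\}}+C_\eps\tau^{-2m}\|PU\|_{B(X,8/\tau)} .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails for some $\eps$, with $C_\eps=l$, for some $\tau_l\geq l$, $U_l$ and $X_l=(s_l,x_l)$, for every $l\in\mathbb N$. Let $\hat U_l(Y)$ be a multiple of $U_l(X_l+Y/\tau_l)$, and let $\rho_l(y)=\tau_l\rho(x_l+y/\tau_l)$, where $Y=(s,y)$. Below, $B_t$ denotes a ball in $\R^{1+n}$, and the norms of $\hat U_l$ are restricted to the rescaled set $\cQ$. We normalize so that
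\[
\|\hat U_l\|_{B_1}=1,\qquad\|\hat U_l\|_{B_8}\leq1/\eps,\qquad\|\hat U_l\|_{B_8\cap\{\rho_l>3/4\}}\leq 1/l .
\]
The correspondingly rescaled function $\tau_l^{-2m}PU_l$ has norm at most $1/l$ on $B_8$. By Lemma \ref{l.cac}, the $H^m$ norms of $\hat U_l$ on $B_5$ are bounded.

Passing to a subsequence, we have $x_l\to x_*$, and $\rho_l\to\rho_*$ uniformly on $B_8$. Moreover,
\begin{equation}\label{e.vert}
|\rho_*(0)|\leq1,\qquad\rho_*(y',y_n+t)\geq\rho_*(y',y_n)+2t/3\quad(t\geq0).
\end{equation}
In particular, $\{\rho_*=0\}$ has measure zero. Let $\Omega=B_5$ in case (i), and $\Omega=B_5\cap\{\rho_*>0\}$ in case (ii). Along a further subsequence, $\hat U_l\to\hat U$ weakly in $H^m$ and strongly in $L^2$, locally in $\Omega$. In case (ii), the $H^1$ bound and integration along the $y_n$ direction show that $\|\hat U_l\|^2_{B_1\cap\{0<\rho_l<\delta\}}\leq C\delta$, uniformly in $l$. Hence, in both cases,
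\[
\|\hat U\|_{B_1\cap\Omega}=1,\qquad\hat U=0\ \text{ on }B_5\cap\{\rho_*>1\}.
\]

Let $a_0^\pm$ and $a^\pm_{\alpha\alpha'}$ be the limits of the coefficients at $x_*$ from $O_\pm$. The rescaled coefficients converge boundedly almost everywhere, and the lower order terms disappear in the limit. Thus, for every $\Phi\in C_0^\infty(\Omega)$,
\begin{equation}\label{e.lim}
\sum_\pm\int_{\Omega\cap\{\pm\rho_*>0\}}\Big(\sum_{|\alpha|=|\alpha'|=m}a^\pm_{\alpha\alpha'}\partial_y^\alpha\hat U\,\overline{\partial_y^{\alpha'}\Phi}+\zeta a_0^\pm\,\partial_s^m\hat U\,\overline{\partial_s^m\Phi}\Big)dY=0 ,
\end{equation}
where the term with the minus sign is absent in case (ii). By Condition \ref{c.op}, each of the constant coefficient operators in \eqref{e.lim} is elliptic. Therefore $\hat U$ is real analytic in $B_5\cap\{\rho_*>0\}$. By \eqref{e.vert}, a segment of length $3/2$ in the $y_n$ direction joins any point of $B_2\cap\{\rho_*>0\}$ to $\{\rho_*>1\}$ inside this set. It follows that $\hat U=0$ on $B_2\cap\{\rho_*>0\}$. This is a contradiction in case (ii).

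In case (i), the integrand with the plus sign vanishes on $B_2\cap\{\rho_*>0\}$, whatever its coefficients are. So \eqref{e.lim} says that $\hat U$ solves the equation with the coefficients $a^-$ in the whole ball $B_2$, and $\hat U$ is analytic there. By \eqref{e.vert}, the open set $B_2\cap\{\rho_*>0\}$ is not empty. Hence $\hat U=0$ in $B_2$, which is again a contradiction.
\end{proof}

Fix $N$ and $L_0$ so that Proposition \ref{p.one} applies to $P$ on $O_+$ and, in case (i), on $O_-$, with $O_1=O$ and with $O_2$ an interval in the variable $s$. Put $L_-=5L_0$. For $L_+\geq L_-$, define on $O$
\[
\varphi=L_\pm p(\rho)-|x|^2\quad\text{where }\pm\rho\geq0,\qquad w_\tau=(1+\tau|\rho|)^{-N}e^{\tau\varphi}.
\]

\begin{proposition}\label{p.loc}
One can choose $L_+$ and $C$ so that the following holds for all large $\tau$. If $\psi$ is a real polynomial of degree at most two with $|\psi'|+|\psi''|\leq\tau$ on an open interval $I$, and $U\in C_0^\infty(I;D(A))$, then
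\begin{equation}\label{e.loc}
\tau^{3m/2}\|w_\tau e^\psi U\|_{B_{4r}}\leq C\cE,\qquad\cE=\|w_\tau e^\psi PU\|_{B_{4r}}+\tau^{2m}\|w_\tau e^\psi U\|_{B_{4r}\setminus B_r}.
\end{equation}
\end{proposition}

\begin{proof}
Write $L=L_+$. In this proof, constants depend on $L$ only if they carry the subscript $L$. Let $\Psi=\psi(s)-\tau|x|^2$ and $K_1=2+8K$. For $-K_1\leq t_1<t_2\leq K_1$, put
\[
M(t_1,t_2)=\tau^{2m}\|e^\Psi U\|_{B_{2r}\cap\{t_1<\tau\rho<t_2\}},\qquad M_0=M(-1,1).
\]
On $\{\tau|\rho|<K_1\}$, the weights $e^\Psi$ and $w_\tau e^\psi$ are comparable up to a factor $C_L$. So replacing $B_{2r}$ by $B_{4r}$ increases $M(t_1,t_2)$ by at most $C_L\cE$. On the part of $I\times O$ lying in a ball of radius $8/\tau$, the weight $e^\Psi$ varies by a factor at most $C$, and $w_\tau$ by a factor at most $C_L$.

\medskip
\emph{Step 1.} We estimate $U$ on each side of the layer. Let $\chi_0\in C^\infty(\R)$ vanish on $(-\infty,1/4]$ and equal $1$ on $[1/2,\infty)$. Let $\chi_1\in C_0^\infty(B_{3r})$ equal $1$ on $B_{2r}$. We apply Proposition \ref{p.one} to $\chi_0(\pm\tau\rho)\chi_1U$, with
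\[
\lambda=L_\pm\tau,\qquad\psi_1=-\tau|x|^2,\qquad\psi_2=\psi .
\]
On the support of this function, $\tau^{-N}e^\ell$ and $w_\tau e^\psi$ are comparable up to the factor $5^N$.

By \eqref{e.rho}, the derivatives of order $k$ of the cut-off function are $O(\tau^k)$. We bound its commutator with $P$ by \eqref{e.int}, on balls of radius $c/\tau$ whose doubles stay in $\{\pm\tau\rho>1/8\}$. The terms containing a derivative of $\chi_1$ are supported outside $B_{2r}$, and they contribute at most $C_L\cE$. The other terms are supported in $\{1/4\leq\pm\tau\rho\leq1/2\}$. Since $p'(0)=1$, we have $\tau p(1/(2\tau))\leq2/3$ for large $\tau$. Hence these terms contribute at most $Ce^{2L/3}M_0+C_L\cE$ on $O_+$, and at most $CM_0+C_L\cE$ on $O_-$.

On the left-hand side of \eqref{e.one}, we have $\lambda^m|\rho|^{-m}\geq c\tau^{2m}$ where $\tau|\rho|<K_1$. Also $\tau p(\rho)\geq3/4$ where $\tau\rho>3/4$, and $\tau p(\rho)\geq-K_1$ where $-K_1<\tau\rho<0$. We obtain
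\begin{align}
\tau^{3m/2}\|w_\tau e^\psi U\|_{B_{2r}\cap\{\tau\rho>1/2\}}+e^{3L/4}M(\tfrac34,K_1)&\leq Ce^{2L/3}M_0+C_L\cE,\label{e.plus}\\
\tau^{3m/2}\|w_\tau e^\psi U\|_{B_{2r}\cap\{\tau\rho<-1/2\}}+M(-K_1,-\tfrac12)&\leq CM_0+C_L\cE.\label{e.minus}
\end{align}
In case (ii), the left-hand side of \eqref{e.minus} is zero.

\medskip
\emph{Step 2.} We estimate $U$ in the layer. Choose a maximal $(1/\tau)$-separated set of points in $\R\times(B_{2r}\cap\{\tau|\rho|<1\})$. The balls of radius $8/\tau$ around these points have bounded overlap and lie in $\R\times(B_{4r}\cap\{\tau|\rho|<K_1\})$. Apply Lemma \ref{l.lay} at each point, multiply by $\tau^{2m}e^\Psi$, and sum the squares. This gives
\[
M_0\leq C\eps M(-K_1,K_1)+C_\eps M(\tfrac34,K_1)+C_{\eps,L}\cE .
\]
Now $M(-K_1,K_1)\leq M(-K_1,-\frac12)+M_0+M(\frac34,K_1)$. By \eqref{e.plus} and \eqref{e.minus}, it follows that
\[
M_0\leq\big(C\eps+C_\eps e^{-L/12}\big)M_0+C_{\eps,L}\cE .
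\]
We first fix $\eps$ small and then $L$ large, and obtain $M_0\leq C_L\cE$. Inserting this bound in \eqref{e.plus} and \eqref{e.minus}, we control $U$ on all of $B_{2r}$. The norm on $B_{4r}\setminus B_{2r}$ is part of $\cE$, so \eqref{e.loc} is proved.
\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem \ref{t.car}]
\emph{Step 1.} We rewrite the local estimate. Let $x_0$ be accessible from $O_+$. Put $\tilde w_\tau=e^{\tau r^2/4}w_\tau$ on $B_{4r}$ and $\tilde w_\tau=0$ elsewhere, and let
\[
Z=\{x\in\overline{B_{4r}}\setminus B_r:\varphi\geq-r^2/2\},\qquad D=\{x\in B_r:\varphi>-r^2/8\}.
\]
On $Z$ we have $L_\pm p(\rho)\geq r^2/2$, so $Z$ is a compact subset of $O_+$. The set $D$ is an open neighbourhood of $x_0$. On $(B_{4r}\setminus B_r)\setminus Z$ we have $\tilde w_\tau\leq e^{-\tau r^2/4}$. Hence there are $c',C'>0$ such that, for large $\tau$,
\begin{equation}\label{e.step}
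\begin{gathered}
\tilde w_\tau\geq e^{c'\tau}\ \text{ on }D,\qquad\tilde w_\tau\leq e^{C'\tau}\ \text{ everywhere},\\
\tau^{3m/2}\|\tilde w_\tau e^\psi U\|\leq C\|\tilde w_\tau e^\psi PU\|+e^{C'\tau}\|e^\psi U\|_Z+\|e^\psi U\| .
\end{gathered}
\end{equation}
A \emph{chain} is a finite sequence $(Z_k,D_k)$, $1\le k\le l$, of such pairs with $Z_k\subset D_0\cup\dots\cup D_{k-1}$, where $D_0=G_0$.

\medskip
\emph{Step 2.} We show that the sets $D_k$ of some chain cover $\overline G$. Let $\cR$ be the set of points of $\overline G$ that belong to some $D_k$, $k\geq0$, of some chain. It is relatively open. Since chains can be concatenated, any compact subset of $\cR$ is covered by a single chain. Consequently,
\begin{equation}\label{e.acc}
\text{if $x_0$ is accessible from $O_+$ and $O_+\subset\cR$, then $x_0\in\cR$.}
\end{equation}

Suppose that $\cR$ meets some $G_j$ without containing it. Then there are an open ball $B\subset\cR$ with $\overline B\subset G_j$ and a point $x_0\in\partial B\setminus\cR$. Writing $\partial B$ locally as a graph, we see that $x_0$ is accessible from a set $O_+\subset B$, in case (i) with $k=j$. This contradicts \eqref{e.acc}. Thus $\cR$ contains every $G_j$ that it meets.

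The two subdomains adjacent to a component of $\Sigma$ are the same along that component. By Condition \ref{c.geo}, the component has a $C^{1,\gamma}$ point, and this point is accessible from either side. So if $\cR$ contains one of the two subdomains, it meets the other one, and hence contains it. Since $G$ is connected and $G_0\subset\cR$, all the $G_j$ lie in $\cR$. By Condition \ref{c.geo} again, every point of $\Gamma\cup\Sigma$ is accessible from at least one side. Hence $\cR=\overline G$, and the claim follows by compactness.

\medskip
\emph{Step 3.} We add up the local estimates. Take a chain covering $\overline G$, and let $\tilde w^{(k)}_\tau$, $c'_k$ and $C'_k$ be the corresponding objects in \eqref{e.step}. Put $c'_0=\eps_0=1$, and choose $\eps_1,\dots,\eps_l\in(0,1]$ successively so that $C'_k\eps_k\leq\min_{0\leq j<k}c'_j\eps_j$. Define
\[
W_\tau=e^\tau\chi_{G_0}+\sum_{k=1}^l\tilde w^{(k)}_{\eps_k\tau},\qquad c_*=\min_k\eps_k .
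\]
Then $1\leq W_\tau\leq(l+1)e^\tau$ on $G$, and $e^{C'_k\eps_k\tau}\leq W_\tau$ on $Z_k$. Summing the estimates \eqref{e.step} with the parameters $\eps_k\tau$, we get
\[
\tau^{3m/2}\|W_\tau e^\psi U\|\leq C\|W_\tau e^\psi PU\|+C\|W_\tau e^\psi U\|+\tau^{3m/2}e^\tau\|e^\psi U\|_{G_0}.
\]
For large $\tau$ this gives \eqref{e.car}. All the choices above can be made for both values of $\zeta$ at once.
\end{proof}

\begin{corollary}\label{c.res}
Let $\tau\geq\tau_0$, and let $\xi\in\mathbb C$ satisfy $\Re\xi=0$ or $|\xi|\leq(c_*\tau)^{2m}$. Then, for all $u\in D(A)$,
\begin{equation}\label{e.res}
\tau^{3m/2}\|W_\tau u\|_G\leq C\|W_\tau(A+\xi)u\|_G+Ce^{2\tau}\|u\|_{G_0}.
\end{equation}
\end{corollary}

\begin{proof}
We can write $\xi=\zeta(\sigma+i\varsigma)^{2m}$ with $\zeta=\pm i$, $\sigma,\varsigma\in\R$ and $|\varsigma|\leq c_*\tau$. Take $0\neq\chi\in C_0^\infty(\R)$, and apply \eqref{e.car} with $I=\R$, $\psi=\varsigma s$ and $U=\chi(s/l)e^{i(\sigma+i\varsigma)s}u$. Divide by $l^{1/2}$ and let $l\to\infty$.
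\end{proof}

\section{Proof of the observability estimate}\label{s.obs}

\begin{proof}[Proof of Theorem \ref{t.obs}]
By \eqref{e.res} with $\xi\in i\R$ and Plancherel's theorem, every $v\in H^1(\R;H)\cap L^2(\R;D(A))$ satisfies
\begin{equation}\label{e.par}
\tau^{3m/2}\|W_\tau v\|\leq C\|W_\tau(v_t+Av)\|+Ce^{2\tau}\|v\|_{G_0},\qquad\tau\geq\tau_0 .
\end{equation}
Let $u=e^{-t\|b\|_\infty}z$. Then $\|u(t)\|_H$ is nonincreasing, and $|u_t+Au|\leq2\|b\|_\infty|u|$. By parabolic regularity, $u\in H^1(t,T;H)\cap L^2(t,T;D(A))$ for every $t>0$.

Let $\eps>0$ be small, and put $k=\eps\tau^{3m/2}$ and $\delta(\tau)=16\tau/k$. Assume that $k\geq\|b\|_\infty$. Given an interval $I=(t,t+\delta(\tau))$ with $0<t\le T-\delta(\tau)$, define
\[
\eta=\exp\big(k\operatorname{dist}(\cdot,\R\setminus I)\big)-1 .
\]
Then $|\eta'|\leq k(\eta+1)\chi_I$ and $\eta\leq e^{8\tau}$, while $\eta\geq e^{4\tau}-1$ on the middle half of $I$. Applying \eqref{e.par} to $\eta u$, we get
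\[
\tau^{3m/2}\|W_\tau\eta u\|\leq3Ck\|W_\tau\eta u\|+Ck\|W_\tau u\|_{I\times G}+Ce^{10\tau}\|u\|_{I\times G_0}.
\]
Fix $\eps$ with $3C\eps\leq1/2$. Since $1\leq W_\tau\leq Ce^\tau$ and $\|u\|_H$ is nonincreasing, we find
\[
\|u(t+\delta(\tau))\|_H\leq Ce^{-3\tau}\|u(t)\|_H+C\delta(\tau)^{-1/2}e^{6\tau}\|u\|_{I\times G_0}.
\]
Hence, for all $\tau\geq C(1+\|b\|_\infty^{2/(3m)})$,
\begin{equation}\label{e.tel}
e^{-14\tau}\|u(t+\delta(\tau))\|_H^2-e^{-18\tau}\|u(t)\|_H^2\leq\|u\|^2_{I\times G_0}.
\end{equation}

We conclude by a telescoping series, as in \cite{Mil}. Let
\[
\tau_*=C_1\big(1+T^{-2/(3m-2)}+\|b\|_\infty^{2/(3m)}\big),\qquad t_0=T,\qquad t_{l+1}=t_l-\delta\big((9/7)^l\tau_*\big).
\]
If $C_1$ is large, then $\sum_{l\ge0}\delta((9/7)^l\tau_*)\leq C\tau_*^{1-3m/2}<T$, so all the $t_l$ are positive. Summing \eqref{e.tel} over the intervals $(t_{l+1},t_l)$, with $\tau=(9/7)^l\tau_*$, we obtain $\|u(T)\|_H\leq e^{7\tau_*}\|u\|_{(0,T)\times G_0}$. Returning to $z$ gives the theorem.
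\end{proof}

\section{Proofs of Theorems \ref{t.spec} and \ref{t.dec}}\label{s.app}

\begin{proof}[Proof of Theorem \ref{t.spec}]
We follow the extension method of \cite{LR95,LZ,LRR20}. Let $u=\sum_{\Lambda_k\leq\Lambda}u_ke_k$ with $\|u\|_H=1$. Put $\mu=\Lambda^{1/(2m)}$, $\delta=\|u\|_{G_0}$ and $\zeta=i$. Define
\[
U(s)=\sum_{\Lambda_k\leq\Lambda}f_k(s)u_ke_k,\qquad f_k(s)=\sum_{l=0}^\infty\frac{\big((-1)^mi\Lambda_k\big)^ls^{2ml+2m-1}}{(2ml+2m-1)!}.
\]
Then $PU=0$, and $|f_k^{(l)}(s)|\leq\mu^le^{\mu|s|}$ for all $s\in\mathbb C$ and $l\geq0$. For $0<s\leq1/\mu$, the modulus of $f_k(s)$ is at least half the first term of its series. Hence
\begin{equation}\label{e.low}
\|U\|_{(0,1)\times G}\geq c\mu^{-2m}.
\end{equation}

\medskip
\emph{Step 1.} We estimate $U$ near $s=0$. Choose a ball $B=B(x_0,r)$, $r\le1$, with $\overline B\subset G_0\cap G_j$ for some $j\geq1$. Interior regularity gives $\|u\|_{H^{4m}(B)}\leq C\Lambda^2$. By interpolation, $\|Au\|_B\leq C\Lambda\delta^{1/2}$. Let
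\[
\tilde U=U-\frac{s^{2m-1}}{(2m-1)!}\,u\quad\text{for }s\geq0,\qquad\tilde U=0\quad\text{for }s<0 .
\]
This function belongs to $H^{2m}((-1,1)\times B)$, with norm at most $Ce^{C\mu}$. It satisfies $|P\tilde U|\leq|Au|$ there.

In $\R\times B$ we have $P=i[(-\partial_s^2)^m-i(-\Delta_{g_j})^m]+R_j$. So we can use Proposition \ref{p.one} with the roles of $s$ and $x$ exchanged, taking
\[
O_1=(-1,1),\quad\rho=2-s,\quad O_2=B,\quad\psi_1=0,\quad\psi_2=-\frac{\lambda|x-x_0|^2}{2L_0},\quad\lambda>L_0 .
\]
We apply it to $\chi\tilde U$, where $\chi\in C_0^\infty((-1,1)\times B)$ equals $1$ near $(0,x_0)$. On $\{s\geq0\}$, the function
\[
\phi=p(2-s)-p(2)-|x-x_0|^2/(2L_0)
\]
is negative except at $(0,x_0)$, where it vanishes. Hence $\phi\leq-2c_1<0$ on $\{s\geq0\}\cap\supp\nabla\chi$. There are $\eps\in(0,1)$ and a ball $B'\subset B$ such that $\chi=1$ and $\phi\geq-c_1$ on $(0,\eps)\times B'$. Thus \eqref{e.one} gives
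\[
\|\tilde U\|_{(0,\eps)\times B'}\leq Ce^{C\mu}\big(e^{c_1\lambda}\delta^{1/2}+e^{-c_1\lambda}\big),\qquad\lambda>L_0 .
\]
Optimizing in $\lambda$, and using $\delta\leq C$, we get
\begin{equation}\label{e.s1}
\|U\|_{(0,\eps)\times B'}\leq Ce^{C\mu}\delta^{1/4}.
\end{equation}

\medskip
\emph{Step 2.} We extend \eqref{e.s1} to a long interval. Let $c_*$ be given by Theorem \ref{t.car} with $B'$ in place of $G_0$. Choose $s_0>2$ so large that $\eps_*=c_*/(2s_0+2)$ satisfies $\eps_*((s_0-1)^2-1)\geq2$.

The function $\mathcal U(s)=\int_0^sU(s')|_{B'}\,ds'$ is entire with values in $L^2(B')$. Its norm is at most $Ce^{C\mu}$ for $|s|\leq s_0+2$, and at most $Ce^{C\mu}\delta^{1/4}$ on $[0,\eps]$. Apply the two-constants theorem to the subharmonic function $\log\|\mathcal U\|_{B'}$ in the disc $|s|<s_0+2$ slit along $[0,\eps]$. It gives $\|\mathcal U(s)\|_{B'}\leq Ce^{C\mu}\delta^\vartheta$ for $|s|\leq s_0+1$, with a fixed $\vartheta>0$. By Cauchy's inequality,
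\begin{equation}\label{e.s2}
\|U\|_{(-s_0,s_0)\times B'}\leq Ce^{C\mu}\delta^\vartheta .
\end{equation}

\medskip
\emph{Step 3.} We apply \eqref{e.car}, with $B'$ in place of $G_0$, to $\chi(s)U$. Here $I=(-s_0,s_0)$, $\psi=-\eps_*\tau s^2$, and $\chi\in C_0^\infty(I)$ equals $1$ for $|s|\leq s_0-1$. The function $P(\chi U)$ is supported in $\{|s|\geq s_0-1\}$ and has norm at most $Ce^{C\mu}$. With \eqref{e.low}, \eqref{e.s2} and the choice of $s_0$, we obtain
\[
\mu^{-2m}\leq Ce^{C\mu}\big(e^{-\tau}+e^{3\tau}\delta^\vartheta\big),\qquad\tau\geq\tau_0 .
\]
Taking $\tau=C_2\mu$ with $C_2$ large, we absorb the first term on the right. This gives $\delta\geq ce^{-C\mu}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.dec}]
Equip $V\times H$ with the energy norm. The operator $\mathcal A(y,z)=(z,-Ay-dz)$, with domain $D(A)\times V$, generates a contraction semigroup. It is invertible and has compact resolvent. In particular, its resolvent is bounded on a segment $i[-\sigma_0,\sigma_0]$ with $\sigma_0>0$.

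Let $\sigma\in\R$, $|\sigma|\geq\sigma_0$, and let $(i\sigma-\mathcal A)(y,z)=(f_0,f_1)$. Then $z=i\sigma y-f_0$ and
\[
(A-\sigma^2+i\sigma d)y=f,\qquad f=f_1+(i\sigma+d)f_0 .
\]
Taking the inner product with $y$, we get
\begin{equation}\label{e.dis}
|\sigma|\,\|d^{1/2}y\|_H^2\leq\|f\|_H\|y\|_H,\qquad\fa(y,y)\leq\sigma^2\|y\|_H^2+\|f\|_H\|y\|_H .
\end{equation}
Corollary \ref{c.res}, with $\xi=-\sigma^2$ and $\tau=\tau_0+c_*^{-1}|\sigma|^{1/m}$, gives
\[
\|y\|_H\leq Ce^{C|\sigma|^{1/m}}\big(\|f\|_H+\|d^{1/2}y\|_H\big).
\]
Together with \eqref{e.dis}, this yields $\|(y,z)\|_{V\times H}\leq Ce^{C|\sigma|^{1/m}}\|(f_0,f_1)\|_{V\times H}$. Since the resolvent is compact, $i\R$ lies in the resolvent set, and
\[
M(\xi):=\sup_{|\sigma|\leq\xi}\|(i\sigma-\mathcal A)^{-1}\|\leq Ce^{C\xi^{1/m}},\qquad\xi\geq0 .
\]
For a bounded semigroup whose generator has no spectrum on $i\R$, the theorem of Batty and Duyckaerts \cite[Theorem 1.5]{BD} states that
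\[
\|e^{t\mathcal A}\mathcal A^{-1}\|\leq\frac{C}{M_{\log}^{-1}(t/C)}\quad\text{for large }t,\qquad M_{\log}(\xi)=M(\xi)\big[\log(1+M(\xi))+\log(1+\xi)\big].
\]
Here $M_{\log}^{-1}(t/C)\geq c(\log t)^m$ for large $t$, and the theorem follows.
\end{proof}

\appendix

\section{Proof of the weighted identity}\label{s.id}

\begin{proof}[Proof of Theorem \ref{t.id}]
A direct computation gives $e^{\ell_k}(-\Delta_k)e^{-\ell_k}=S_k+J_k$, where $S_k$ is symmetric and $J_k$ is skew-symmetric. Hence $-e^\ell(\Delta_1+\mu\Delta_2)u=\cS v+\cJ v$, with $\cS$ symmetric and $\cJ$ skew-symmetric. Operators acting in different variables commute, and $|\mu|=1$. Therefore
\[
[\cS,\cJ]=[S_1,J_1]+(\mu')^2[S_2,J_2]-(\mu'')^2[J_2,S_2]=[S_1,J_1]+[S_2,J_2],
\]
and so
\[
\|\cS v+\cJ v\|^2=\|\cS v\|^2+\|\cJ v\|^2+2\sum_{k=1}^2\Re(S_kv,J_kv).
\]
Since $S_k$ and $J_k$ have real coefficients, it is enough to compute the last terms for real $v$. We omit the index $k$ on the operators. Integration by parts gives
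\begin{align*}
-2\int\Delta v\,(2\nabla\ell_k\cdot\nabla v+v\Delta\ell_k)
&=\int\Big[4\nabla^2\ell_k(\nabla v,\nabla v)+2\operatorname{div}\big(|\nabla v|^2\nabla\ell_k\big)+\nabla\Delta\ell_k\cdot\nabla(v^2)\Big]\\
&=\int\Big[4\nabla^2\ell_k(\nabla v,\nabla v)-v^2\Delta^2\ell_k\Big],
\end{align*}
and
\[
-2\int|\nabla\ell_k|^2v\,(2\nabla\ell_k\cdot\nabla v+v\Delta\ell_k)=-2\int|\nabla\ell_k|^2\operatorname{div}(v^2\nabla\ell_k)=4\int\nabla^2\ell_k(\nabla\ell_k,\nabla\ell_k)\,v^2 .
\]
Adding these identities proves \eqref{e.id}.
\end{proof}

\end{document}
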